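# FINITE-DIMENSIONAL APPROXIMATION, HYDRODYNAMICS AND LONG-RANGE CORRELATIONS FOR LATTICE GASES WITH UNKNOWN INVARIANT MEASURES

Claude

*Autonomous unpublished manuscript*

We consider particles in $\mathbb Z^d$, $d\ge2$, performing symmetric random walks whose rates depend weakly, but otherwise arbitrarily, on the nearby configuration. In general these systems are neither reversible nor attractive, and their invariant measures are not explicit. We prove that there is exactly one ergodic stationary state at each density, that the self-diffusion matrix on large tori converges to its infinite-volume value, and that this matrix governs the hydrodynamic limit. We also prove that the stationary density fluctuations are Gaussian, with a structure factor that is generically discontinuous at the origin. For these systems, this establishes the long-range correlations predicted by Garrido, Lebowitz, Maes and Spohn. The proof rests on a maximal regularity estimate for the response to the addition of one particle.

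**1. Introduction.** Kipnis and Varadhan [14] proved that a tagged particle in the symmetric exclusion process rescales to a Brownian motion. Landim, Olla and Varadhan [15] showed that its diffusion matrix is the limit of the corresponding matrices on large tori. Jara [12] extended this to the mean zero case, and to the asymmetric case in $d\ge3$. These proofs start from explicit invariant measures and the equivalence of ensembles. The same is true of the entropy methods for hydrodynamic limits [13, 22] and of recent refinements such as [8, 16].

Explicit invariant measures are exceptional, and an arbitrarily small change of the rates usually destroys them. It is then unclear whether the stationary state on the torus has a thermodynamic limit at all. One expects a unique ergodic state at each density and a nonlinear diffusion equation on large scales [20]. Garrido, Lebowitz, Maes and Spohn [10] and Grinstein, Lee and Sachdev [11] also predicted that anisotropic conservative dynamics generically produce stationary correlations of order $|x|^{-d}$, however weak the interaction.

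This prediction is supported by fluctuating hydrodynamics, formal expansions [10, 18] and solvable examples [21]. For attractive systems, coupling can replace knowledge of the invariant measures in a hydrodynamic limit, as in [3]. Bricmont and Kupiainen [5] derived diffusion for weakly coupled conservative maps by renormalization. We know of no earlier proof of the above picture for an open class of nonattractive lattice gases.

In this article we give such a proof for *balanced* lattice gases close to independent random walks. Balanced means that each particle jumps by $z$ and by $-z$ at the same rate. The interaction is small but fixed, and does not vanish in the scaling limit. If $D(\alpha)$ is the self-diffusion matrix at density $\alpha$, the hydrodynamic equation and the stationary structure factor are

$$\partial_t\rho=\frac12\sum_{j,l}\partial_j\partial_l\big[\rho D_{jl}(\rho)\big],\qquad S_\alpha(k)=\frac{\alpha\,k\cdot D(\alpha)k}{k\cdot(\alpha D)'(\alpha)k}.$$

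The main idea is that the response of an observable to one added particle solves a closed linear equation of nondivergence type. Its perturbation term involves configurations that differ from the present one by a single jump. Such terms are controlled by the quadratic variation of a martingale, so no reference measure is needed.

Differentiating the semigroup is in the spirit of Bakry and Émery [4], and absorbing a small nondivergence perturbation goes back to Cordes [7]. We also use correctors as in [19], the $H_{-1}$ method as in [9], and a Boltzmann–Gibbs principle as in [6]. Our method does not cover hard-core exclusion, unbalanced rates or strong interactions. We obtain the $|x|^{-d}$ law in the sense of distributions, and a pointwise upper bound only with an arbitrarily small loss in the exponent.

Section 2 states the results, and Section 3 proves the estimate for the linearized equation. Section 4 constructs the stationary states, and Section 5 treats the torus. Sections 6 and 7 deal with fluctuations.

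**2. Notation and results.** Fix $d\ge2$, nonzero vectors $z_1,\dots,z_m$ generating $\mathbb Z^d$, and numbers $p_1,\dots,p_m>0$. Let $B=\{0,\pm z_1,\dots,\pm z_m\}$. A configuration $\eta$ has $\eta_x\in\{0,1,2,\dots\}$ particles at $x$. We write $\delta_x$ for one particle at $x$, and

$$\eta^{x,y}=\eta-\delta_x+\delta_y,\qquad (\tau_x\eta)_y=\eta_{x+y},\qquad \partial_xf(\eta)=f(\eta+\delta_x)-f(\eta).$$

The generator is

$$Lf(\eta)=\sum_{x}\sum_{i=1}^m\sum_\pm g_i(\tau_x\eta)\big[f(\eta^{x,x\pm z_i})-f(\eta)\big],\qquad g_i=p_i\eta_0+v_i .$$

We assume the following.

(H) *Each $v_i$ depends only on $(\eta_x)_{x\in B}$, vanishes when $\eta_0=0$, and satisfies $\|\partial_xv_i\|_\infty\le\varepsilon$ for all $x$.*

In particular $|v_i|\le\varepsilon\eta_0$. We fix $\delta\in(0,1/2]$. Throughout, $\varepsilon\le\varepsilon_0$, where $\varepsilon_0>0$ depends only on $d$, $\delta$ and the $z_i,p_i$.

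The state space is $\Omega=\{\eta:\|\eta\|<\infty\}$, where $\|\eta\|=\sum_xe^{-|x|}|\eta_x|$. Let $\mathrm{Lip}$ be the space of Lipschitz functions on $\Omega$, and $\mathrm{Lip}_b$ the algebra of bounded ones. Since the rates are Lipschitz, the standard construction (see [2]) gives a Markov process with semigroup $P_t$. In the basic coupling, each discrepancy moves and creates new ones at a bounded rate. Hence

$$E\|\eta_t-\eta'_t\|\le e^{Ct}\|\eta_0-\eta_0'\|. \tag{1}$$

So $P_t$ preserves $\mathrm{Lip}$, and Dynkin's formula holds in this class. We call a measure *ergodic* if it is invariant and ergodic under translations. Its *density* is the mean occupation of a site.

THEOREM 1. *For each $\alpha\ge0$ there is an ergodic stationary measure $\nu_\alpha$ of density $\alpha$, with finite second moments and the following properties.*

(i) *For every ergodic $\lambda$ of density $\alpha$ and every $f\in\mathrm{Lip}$, $S^{-1}\int_0^S\lambda(P_tf)\,dt\to\nu_\alpha(f)$ as $S\to\infty$. Every translation invariant stationary measure of finite density is a mixture of the $\nu_\alpha$.*

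(ii) *For $f,f'\in\mathrm{Lip}$, $|\mathrm{Cov}_{\nu_\alpha}(f,\tau_xf')|\le C(1+|x|)^{-d+\delta}$.*

(iii) *For local $f\in\mathrm{Lip}$, the function $\bar f(\alpha)=\nu_\alpha(f)$ is $C^1$ on $(0,\infty)$.*

Define

$$\varphi_i(\alpha)=\nu_\alpha(g_i),\qquad \psi_i(\alpha)=\nu_\alpha(v_i),\qquad D(\alpha)=\frac2\alpha\sum_i\varphi_i(\alpha)\,z_i\otimes z_i .$$

We will see that $|\psi_i'|\le C\varepsilon$, so that $\varphi_i'>0$.

On the torus $T_N^d=(\mathbb Z/N\mathbb Z)^d$, the process with $K$ particles is irreducible. Let $\mu_{N,K}$ be its stationary measure. At each jump from a site, the moving particle is chosen uniformly among those present. Tag one particle, and let $D_{N,K}$ be the covariance matrix of the Brownian limit of its position, lifted to $\mathbb Z^d$.

THEOREM 2. *Let $\alpha>0$. Under the Palm measure $\alpha^{-1}\eta_0\,\nu_\alpha(d\eta)$, a particle tagged at the origin satisfies the invariance principle with matrix $D(\alpha)$. If $N\to\infty$ and $K/N^d\to\alpha$, then $\mu_{N,K}\to\nu_\alpha$ locally and $D_{N,K}\to D(\alpha)$.*

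THEOREM 3. *Start the process on $T_N^d$ from configurations with $\sup_NN^{-d}\sum_x\eta_x^2<\infty$ whose empirical measures converge to $\rho_0(u)\,du$. For every $t\ge0$, the empirical measure at time $tN^2$ converges in probability to $\rho(t,u)\,du$. Here $\rho$ is the unique solution in $L^2_{\rm loc}([0,\infty);L^2)\cap C([0,\infty);H_{-1})$ of*

$$\partial_t\rho=\sum_i(z_i\cdot\nabla)^2\varphi_i(\rho),\qquad\rho(0)=\rho_0. \tag{2}$$

For a test function $G$, let $Y_N(G)=N^{-d/2}\sum_xG(x/N)(\eta_x-\alpha)$.

THEOREM 4. *Let $\alpha>0$ and $G\in C_c^\infty(\mathbb R^d)$. Under $\nu_\alpha$, $Y_N(G)$ converges in law and in variance to a centered Gaussian variable with variance*

$$\int|\hat G(k)|^2S_\alpha(k)\frac{dk}{(2\pi)^d},\qquad S_\alpha(k)=\frac{\sum_i\varphi_i(\alpha)(z_i\cdot k)^2}{\sum_i\varphi_i'(\alpha)(z_i\cdot k)^2}.$$

The function $S_\alpha$ is homogeneous of degree zero, so it is discontinuous at the origin unless it is constant. Let $C_\alpha(x)=\mathrm{Cov}_{\nu_\alpha}(\eta_0,\eta_x)$, and let $\pi_\alpha$ be the Poisson product measure of density $\alpha$.

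COROLLARY 1. (i) *If $S_\alpha$ is not constant, then $\sum_x|C_\alpha(x)|=\infty$ and $\limsup_{x\to\infty}|x|^d|C_\alpha(x)|>0$.*

(ii) *Let $v_i=\varepsilon w_i$ with $w_i$ fixed, and put $W_i(\alpha)=\pi_\alpha(w_i)$. Suppose that $\sum_i(W_i-\alpha W_i')(\alpha)\,z_i\otimes z_i$ is not a multiple of $\sum_ip_i\,z_i\otimes z_i$. Then $S_\alpha$ is not constant for all small $\varepsilon>0$.*

For example, take nearest-neighbor jumps $z_i=e_i$, and $w_i=0$ for $i\ge2$. The condition in (ii) holds at every density for the anisotropic zero-range process $w_1=\mathbf 1\{\eta_0\ge1\}$. It also holds at every density for the nonattractive model $w_1=\mathbf 1\{\eta_0\ge1,\ \eta_{e_2}=0\}$.

**3. The linearized equation.** For a function $U_x$ of $x\in\mathbb Z^d$, put

$$\Delta_iU_x=U_{x+z_i}+U_{x-z_i}-2U_x,\qquad \Delta=\sum_ip_i\Delta_i .$$

Let $|\nabla U_x|$ be the maximum of $|U_{x+z}-U_x|$ over $|z|\le\max_i|z_i|$. Fourier inversion shows that the kernel $q_t$ of $e^{t\Delta}$ and its differences of order $k$ satisfy

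$$|\nabla^kq_t(x)|\le C_k(1+t)^{-(d+k)/2}e^{-|x|/\sqrt{1+t}}. \tag{3}$$

We write $\langle t,x\rangle=(1+|t|+|x|^2)^{1/2}$ and

$$\Gamma(f)(\eta)=\sum_{x,i,\pm}g_i(\tau_x\eta)\big[f(\eta^{x,x\pm z_i})-f(\eta)\big]^2 .$$

If $U_x=\partial_xu$, then $u(\eta^{y,y'})-u(\eta)=(U_{y'}-U_y)(\eta-\delta_y)$. Therefore

$$\Gamma(u)(\eta)\le C\sum_x\eta_x|\nabla U_x(\eta-\delta_x)|^2. \tag{4}$$

The same identity and the product rule for $\partial_x$ give $\partial_xLu=(\mathcal AU)_x$. Here $\mathcal A=L+\Delta+\mathcal B$, the operator $L$ acts on the variable $\eta$, and

$$(\mathcal BU)_x(\eta)=\sum_i\sum_{y\in x+B}(\partial_x\tau_yv_i)(\eta)\,(\Delta_iU)_y(\eta+\delta_x-\delta_y).$$

Only second differences of $U$ appear in $\mathcal B$, because the rates are balanced. A term with $y\ne x$ vanishes unless $\eta_y\ge1$. In that case $\eta\to\eta^{y,x}$ is a jump of the process, and its rate is at least $\frac12\min_ip_i$. Hence

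$$|(\mathcal BU)_x|^2\le C\varepsilon^2\sum_i\sum_{y\in x+B}\big[(\Delta_iU_y)^2+\Gamma(\Delta_iU_y)\big]. \tag{5}$$

Fix a terminal time $T$. A *field* is a measurable function $F_x(t,\eta)$, $t\le T$, that is continuous in $\eta$ and bounded on bounded time intervals. Put

$$(\mathcal GF)_x(t,\eta)=E_{t,\eta}\int_t^T\sum_yq_{s-t}(x-y)F_y(s,\eta_s)\,ds,$$

where under $E_{t,\eta}$ the process starts from $\eta$ at time $t$. We say that $U$ *has source* $b$ if $U=\mathcal G(\mathcal BU+b)$. This is the mild form of

$$(\partial_t+\mathcal A)U+b=0,\qquad U(T)=0.$$

Since $\mathcal B$ is bounded in the supremum norm, Picard iteration gives a unique solution,

$$U=\mathcal GF,\qquad F=\sum_{n\ge0}(\mathcal B\mathcal G)^nb. \tag{6}$$

Suppose that $u(t)=\int_t^TP_{s-t}\Phi_s\,ds$, where the $\Phi_s$ are uniformly Lipschitz and piecewise continuous in $s$. Then, by Dynkin's formula, $U_x=\partial_xu$ has source $\partial_x\Phi$.

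Fix $(t,x,\eta)$, $R\ge1$ and $\kappa\in\{0,\,d+2-\delta\}$. Define

$$\omega(s,y)=\frac{(R+\langle T-s,y\rangle)^{\kappa}}{\langle s-t,y-x\rangle^{d+1}},\qquad \|F\|_\omega^2=E_{t,\eta}\int_t^T\sum_y\omega(s,y)F_y(s,\eta_s)^2\,ds .$$

We have $|\partial_s\omega|\le C\omega$, and the values of $\omega$ at neighboring sites are comparable.

LEMMA 1. *There is a constant $C$, independent of $t,x,\eta,R,T$, such that $\|\mathcal B\mathcal GF\|_\omega\le C\varepsilon\|F\|_\omega$ for every field $F$.*

PROOF. Let $Z=\Delta_i\mathcal GF$. By the Markov property, $Z_y(s,\eta_s)$ is the conditional expectation, given the past at time $s$, of

$$\int_s^T\sum_{y'}\Delta_iq_{s'-s}(y-y')F_{y'}(s',\eta_{s'})\,ds' .$$

For a fixed trajectory, this is a space-time convolution. It is bounded on $L^2(\mathbb R\times\mathbb Z^d)$, since its symbol is bounded by $1/p_i$. Split its kernel smoothly at time one. The short-time part is bounded on $L^2(\omega)$ by (3). Also by (3), the remainder is a Calderón–Zygmund kernel for the parabolic distance on $\mathbb R\times\mathbb Z^d$.

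We use the weighted Calderón–Zygmund theorem: on a space of homogeneous type, such an operator is bounded on $L^2(\omega)$, with norm controlled by the $A_2$ constant of $\omega$ (see [1]). For $0\le a<d+2$, the weights $\langle\cdot\rangle^{-a}$ and $(R+\langle\cdot\rangle)^{-a}$ are in $A_1$, uniformly in $R$ and in the center. Our $\omega$ is a quotient of two such weights, so it is in $A_2$ uniformly. Applying the theorem to each trajectory and using Jensen's inequality, we get

$$\|Z\|_\omega\le C\|F\|_\omega .$$

Next, $Z_y(s,\eta_s)+\int_t^s(\Delta Z+\Delta_iF)_y\,ds'$ is a martingale. Its predictable quadratic variation is at least $\int\Gamma(Z_y)\,ds$. Apply Itô's formula to $\omega(s,y)Z_y(s,\eta_s)^2$, which vanishes at $s=T$. This gives

$$E_{t,\eta}\int_t^T\omega\,\Gamma(Z_y)\,ds\le E_{t,\eta}\int_t^T\Big[|\partial_s\omega|Z_y^2+2\omega|Z_y|\,|\Delta Z+\Delta_iF|_y\Big]ds .$$

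The sum over $y$ of the right-hand side is at most $C(\|Z\|_\omega^2+\|F\|^2_\omega)$. The lemma now follows from (5). □

THEOREM 5. *Let $U$ have source $b$.*

(a) *If $S\ge1$ and $T-t\le S$, then for every $x$ and $\eta$,*

$$\frac{|U_x(t,\eta)|^2}{S}+|\nabla U_x(t,\eta)|^2\le C\sqrt S\;E_{t,\eta}\int_t^T\sum_y\frac{b_y(s,\eta_s)^2}{\langle s-t,y-x\rangle^{d+1}}\,ds .$$

*In particular, $|U|\le CS\|b\|_\infty$ and $|\nabla U|\le C\sqrt S\|b\|_\infty$.*

(b) *If $R\ge1$ and $|b_y(s)|\le R^{-2}e^{-|y|/R}\,\mathbf 1\{T-R^2\le s\le T\}$, then for every $t\le T$, $x$ and $\eta$,*

$$|U_x(t,\eta)|+\sigma|\nabla U_x(t,\eta)|\le C(R/\sigma)^{d-\delta/2},\qquad\sigma=R+\langle T-t,x\rangle .$$

PROOF. For small $\varepsilon$, Lemma 1 and (6) give $\|F\|_\omega\le2\|b\|_\omega$. By Schwarz's inequality, for $k=0,1$,

$$|\nabla^kU_x(t,\eta)|^2\le CI_k\|b\|_\omega^2,\qquad I_k=\int_t^T\sum_y\frac{|\nabla^kq_{s-t}(x-y)|^2}{\omega(s,y)}\,ds .$$

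For (a), take $\kappa=0$. By (3), $I_k\le CS^{3/2-k}$. The last assertion follows from $\int_0^S\sum_y\langle s,y\rangle^{-d-1}ds\le C\sqrt S$.

For (b), take $\kappa=d+2-\delta$. Then $\|b\|_\omega^2\le CR^{d-2+\kappa}\sigma^{-d-1}$, and

$$I_k\le C\int\sum_y\langle s-t,y-x\rangle^{-(d-1+2k)}\,(R+\langle T-s,y\rangle)^{-\kappa}\,ds .$$

Both exponents are smaller than the parabolic dimension $d+2$, and their sum is larger, since $d>1+\delta$. Hence $I_k\le C\sigma^{3-2k-\kappa}$. Multiplying the two bounds gives (b). □

We record a consequence for $f\in\mathrm{Lip}$. Let $\beta$ be smooth, with $\beta(0)=0$ and $\beta=1$ on $[1,\infty)$. The function $u(t)=\beta(T-t)P_{T-t}f$ corresponds to $\Phi_t=\beta'(T-t)P_{T-t}f$. By (1) and Theorem 5(b) with $R=1$,

$$|\partial_xP_sf|+\langle s,x\rangle\,|\nabla\partial_xP_sf|\le C_f\langle s,x\rangle^{-d+\delta/2}, \tag{7}$$

uniformly in $\eta$.

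**4. Proof of Theorem 1.**

4.1. *Existence and decay of correlations.* Let $\lambda_t=\pi_\alpha P_t$ and $f\in\mathrm{Lip}$. Dynkin's martingale gives

$$\mathrm{Var}_{\lambda_t}(P_sf)=\mathrm{Var}_{\pi_\alpha}(P_{t+s}f)+\int_0^t\lambda_{t'}\big(\Gamma(P_{s+t-t'}f)\big)\,dt' .$$

Use the Poisson Poincaré inequality $\mathrm{Var}_{\pi_\alpha}(u)\le\alpha\sum_x\|\partial_xu\|_\infty^2$, together with (4) and (7). Since $\lambda_{t'}$ has density $\alpha$,

$$\sup_t\mathrm{Var}_{\lambda_t}(P_sf)\le C_f\,\alpha\,(1+s)^{-(d-\delta)/2}. \tag{8}$$

In particular, the second moments of $\lambda_t$ are bounded. So $\{\lambda_t\}$ is tight in $\Omega$, and expectations of Lipschitz functions converge along weakly convergent subsequences. By (7),

$$\Big|\frac d{dt}\lambda_t(f)\Big|=|\pi_\alpha(LP_tf)|\le C\alpha\sum_x\langle t,x\rangle^{-d-1+\delta/2}\longrightarrow0 .$$

Let $\nu_\alpha$ be a limit point of $\lambda_t$ as $t\to\infty$. It is stationary and translation invariant, and it has density $\alpha$. By Fatou's lemma it satisfies (8). Thus $\mathrm{Var}_{\nu_\alpha}(P_sf)\to0$, and

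$$\mathrm{Var}_{\nu_\alpha}(f)=\int_0^\infty\nu_\alpha\big(\Gamma(P_sf)\big)\,ds. \tag{9}$$

Polarizing (9) and using (7), we find

$$|\mathrm{Cov}_{\nu_\alpha}(f,\tau_xf')|\le C\int_0^\infty\sum_y\big(\langle s,y\rangle\langle s,y-x\rangle\big)^{-d-1+\delta/2}ds\le C(1+|x|)^{-d+\delta}.$$

This proves (ii), and it shows that $\nu_\alpha$ is ergodic.

4.2. *Uniqueness.* For $f\in\mathrm{Lip}$, the function $\dot f=\sum_y\partial_0\tau_yf$ is bounded and continuous. Given a bounded function $\zeta$ on $[0,1]$, put

$$u_S=\frac1S\int_0^S\zeta(s/S)P_sf\,ds,\qquad V^S_x=\sum_y\partial_x\tau_yu_S .$$

By linearity, $V^S$ is the value at time $0$ of the solution on $[0,S]$ with source $S^{-1}\zeta(t/S)\tau_x\dot f$. Theorem 5(a) gives

$$|V^S|+\sqrt S\,|\nabla V^S|\le C\|\zeta\|_\infty\|\dot f\|_\infty. \tag{10}$$

LEMMA 2. *If $\lambda$ is ergodic with density $\alpha$, then $\lambda(u_S)\to\bar f(\alpha)\int_0^1\zeta$.*

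PROOF. Take independent configurations $\eta\sim\lambda$ and $\eta'\sim\nu_\alpha$. Let $\Lambda$ be a large cube tiled by cubes of side $\ell$. We transform $\eta$ into $\eta'$ inside $\Lambda$, and follow the change of $\sum_y\tau_yu_S$.

In a small cube where the particle numbers are $k$ and $k'$, move $\min(k,k')$ particles, and add or remove $|k-k'|$ particles. By (10), each move costs at most $C\ell/\sqrt S$, and each addition or removal costs at most $C$.

Since $u_S\in\mathrm{Lip}$, the expected total change is $|\Lambda|\,[\nu_\alpha(u_S)-\lambda(u_S)]+o(|\Lambda|)$. Therefore

$$|\nu_\alpha(u_S)-\lambda(u_S)|\le C\alpha\ell/\sqrt S+C\ell^{-d}E|k-k'| .$$

Let $S\to\infty$, and then let $\ell\to\infty$ using the ergodic theorem. □

Taking $\zeta=1$ gives the first assertion of (i). For the second, decompose a translation invariant stationary measure into ergodic components. Then apply the first assertion to each component, with $f\in\mathrm{Lip}_b$.

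Let $\lambda^a$ be the law of the sum of independent configurations with laws $\nu_{\alpha_1}$ and $\pi_{a-\alpha_1}$. It is ergodic with density $a$. By translation invariance, $\frac d{da}\lambda^a(u_S)=\lambda^a(V_0^S)$. If $\int\zeta=1$, Lemma 2 gives

$$\bar f(\alpha_2)-\bar f(\alpha_1)=\lim_{S\to\infty}\int_{\alpha_1}^{\alpha_2}\lambda^a(V_0^S)\,da. \tag{11}$$

By (10), $\bar f$ is Lipschitz with constant $C\|\dot f\|_\infty$. In particular, $\psi_i$ is Lipschitz with constant $C\varepsilon$.

4.3. *Correctors and differentiability.* Identify a function $\chi(\eta)$ with the field $\tau_x\chi$. Then $\Delta$, $\mathcal B$ and $\mathcal A$ act on functions, and $\Delta$, $\mathcal B$, $e^{s\Delta}$ preserve $\mathrm{Lip}_b$. Write $\|\cdot\|_2$ for the norm of $L^2(\nu_\alpha)$.

LEMMA 3. *Let $f_0\in\mathrm{Lip}_b$. There is a constant $c$, with $|c-\nu_\alpha(f_0)|\le C\varepsilon\|f_0\|_2$, that has the following property. One can find $\chi,r\in\mathrm{Lip}_b$ with $L\chi\in\mathrm{Lip}_b$,*

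$$f_0+\mathcal A\chi=c+r,$$

*and $\|r\|_2$ arbitrarily small.*

PROOF. For $f\in\mathrm{Lip}_b$, define

$$Q_Sf=\int_0^S(1-s/S)P_se^{s\Delta}f\,ds,\qquad M_Sf=\frac1S\int_0^SP_se^{s\Delta}f\,ds .$$

Both belong to $\mathrm{Lip}_b$, and $(L+\Delta)Q_Sf=M_Sf-f$. By ergodicity, $e^{s\Delta}f\to\nu_\alpha(f)$ in $L^2(\nu_\alpha)$. Hence $M_Sf\to\nu_\alpha(f)$ as well.

The spectral subspaces $\{2^{-j}<-\Delta\le2^{1-j}\}$ are orthogonal, and they are preserved by the contractions $P_s$. On the $j$th one, $\|\Delta_i\|\le C2^{-j}$ and $\|Q_S\|\le2^j$. Also, $\Delta_i$ vanishes on the kernel of $\Delta$. So $Z=\Delta_iQ_Sf$ satisfies $\|Z\|_2\le C\|f\|_2$.

Moreover, $LZ=\Delta_i(M_Sf-f)-\Delta Z$. By stationarity,

$$\nu_\alpha(\Gamma(Z))=-2\nu_\alpha(Z\,LZ)\le C\|f\|_2^2 .$$

Now (5) gives $\|\mathcal BQ_Sf\|_2\le C\varepsilon\|f\|_2$, uniformly in $S$.

Define recursively

$$\chi_n=Q_{S_n}f_n,\qquad f_{n+1}=\mathcal B\chi_n+M_{S_n}f_n-\nu_\alpha(f_n).$$

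Choose the $S_n$ so large that $\|f_n\|_2\le(2C\varepsilon)^n\|f_0\|_2$. We have $f_n+\mathcal A\chi_n=\nu_\alpha(f_n)+f_{n+1}$. So we may take $c=\sum_n\nu_\alpha(f_n)$ and $\chi=\sum_{n<n_0}\chi_n$, with $n_0$ large. □

Let $f\in\mathrm{Lip}$ be local, and apply Lemma 3 at density $\alpha$ to $f_0=\dot f$. Take $\zeta(t)=2(1-t)$. From the solution that defines $V^S$, subtract the field

$$S^{-1}\zeta(t/S)\,\tau_x\chi+c\int_{t/S}^1\zeta .$$

The difference vanishes at time $S$ and has source $S^{-1}\zeta(t/S)\tau_xr+O(S^{-2})$. By Theorem 5(a) and translation invariance,

$$\lambda^a\big(|V_0^S-c|^2\big)\le\frac C{\sqrt S}\int_0^S\frac{\lambda^a(P_sr^2)}{\sqrt{1+s}}\,ds+o(1).$$

By Lemma 2 and the boundedness of $r$, the upper limit of the right-hand side is at most $C\nu_a(r^2)$. Then (11) gives

$$|\bar f(\alpha_2)-\bar f(\alpha_1)-c(\alpha_2-\alpha_1)|\le C\int_{\alpha_1}^{\alpha_2}\nu_a(r^2)^{1/2}\,da .$$

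The function $a\mapsto\nu_a(r^2)$ is continuous, and its value at $\alpha$ can be made arbitrarily small. So the difference quotients of $\bar f$ tend to $c$ as $\alpha_1,\alpha_2\to\alpha$. Since this holds at every $\alpha>0$, $\bar f$ is $C^1$, and

$$\bar f'(\alpha)=c=\nu_\alpha(\dot f)+O(\varepsilon\|\dot f\|_\infty). \tag{12}$$

This completes the proof of Theorem 1. □

**5. Proofs of Theorems 2 and 3.** A superscript $\ell$ denotes the average over a cube of side $\ell$. Put

$$\mathsf e_i=v_i^\ell-\psi_i(\eta^\ell),\qquad\text{so that}\qquad|\mathsf e_i|\le2\varepsilon\eta^\ell .$$

Average the law of the process on $T_N^d$ over translations and over the time interval $[0,TN^2]$, and extend configurations periodically. If $K/N^d$ is bounded, these averages are tight. Their limit points are translation invariant and have finite density. They are also stationary, because the basic coupling shows that the torus semigroup converges locally to $P_t$.

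By Theorem 1(i), each limit point is a mixture of the $\nu_\alpha$. The ergodic theorem then gives the one-block estimate: for every $M$,

$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^TE\,N^{-d}\sum_x\big(\mathsf e_i^2\,\mathbf 1\{\eta^\ell\le M\}\big)(\tau_x\eta_{tN^2})\,dt=0. \tag{13}$$

5.1. *The hydrodynamic limit.* Extend $\psi_i$ by zero to negative arguments. Use the $H_{-1}$ norm defined by $\sum_ip_i(z_i\cdot\nabla)^2$. For this pivot space, the operator $\rho\mapsto-\sum_i(z_i\cdot\nabla)^2\varphi_i(\rho)$ is Lipschitz and strongly monotone on $L^2$ functions of given mean. This is because $\varphi_i(\rho)=p_i\rho+\psi_i(\rho)$, with $\psi_i$ having Lipschitz constant $C\varepsilon$. So (2) has a unique solution in the stated class ([17], Chapter 2).

Let $\rho^\theta$ and $\psi_i^\theta$ be the spatial mollifications of $\rho$ and $\psi_i(\rho)$ at scale $\theta$. Define

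$$a(t,x)=\eta^\ell_{tN^2}(x)-\rho^\theta(t,x/N)-m_N(t),$$

where $m_N(t)$ is chosen so that $\sum_xa(t,x)=0$. Then $m_N\to0$ uniformly on $[0,T]$. Let $\langle\cdot,\cdot\rangle_N$ and $\|\cdot\|_N$ refer to normalized counting measure on $T_N^d$, and put

$$\mathcal E(t)=N^{-2}E\langle a,(-\Delta)^{-1}a\rangle_N .$$

The drift of $a$ is $N^2\big[\Delta a+\sum_i\Delta_i(v_i^\ell-\psi_i^\theta)\big]$, up to an error $O_\theta(1/N)$ in $L^2$ of space and time. The operators $\Delta_i\Delta^{-1}$ are uniformly bounded. The increment of $a$ at a jump is a discrete gradient of a function whose squares sum to $\ell^{-d}$. So the quadratic variation contributes at most $C\ell^{-d}$ to $\mathcal E'$. By Young's inequality,

$$\mathcal E(t)+\int_0^tE\|a\|_N^2\le\mathcal E(0)+C\sum_i\int_0^tE\|v_i^\ell-\psi_i^\theta\|_N^2+Ct\ell^{-d}+o(1), \tag{14}$$

where $o(1)$ refers to $N\to\infty$. Write

$$v_i^\ell-\psi_i^\theta=\mathsf e_i+\big[\psi_i(\eta^\ell)-\psi_i(\rho^\theta)\big]+\big[\psi_i(\rho^\theta)-\psi_i^\theta\big].$$

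The second term is at most $C\varepsilon(|a|+|m_N|)$. Choose $M>2\sup|\rho^\theta|$. On $\{\eta^\ell>M\}$, the first term obeys the same bound. For small $\varepsilon$, these contributions are absorbed by the left-hand side of (14).

The rest of the first term is handled by (13). The third term tends to zero in $L^2$ as $\theta\to0$. Finally, the initial data converge weakly in $L^2$, hence strongly in $H_{-1}$.

So the left-hand side of (14) vanishes as $N\to\infty$, $\ell\to\infty$ and $\theta\to0$, in this order. This proves Theorem 3. □

5.2. *The tagged particle.* Apply the same computation under $\mu_{N,K}$, with $\rho$ equal to the constant $\alpha_N=K/N^d$. By stationarity, $\mathcal E(t)=\mathcal E(0)$, so these two terms cancel in (14). We obtain

$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\mu_{N,K}\Big((\eta^\ell-\alpha_N)^2+\sum_i\mathsf e_i^2\Big)=0 .$$

Every limit point of $\mu_{N,K}$ is a mixture of the $\nu_a$, so it must be $\nu_\alpha$. Also $\mu_{N,K}(v_i)=\mu_{N,K}(v_i^\ell)\to\psi_i(\alpha)$.

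A tagged particle at $x$ jumps by each of $\pm z_i$ at rate $g_i(\tau_x\eta)/\eta_x$. These rates are bounded above and below, and the position is a martingale. By translation invariance, the Palm measure is stationary for the environment seen from the particle. On the torus this environment is an irreducible finite chain. Hence

$$D_{N,K}=\frac2{\alpha_N}\sum_i\mu_{N,K}(g_i)\,z_i\otimes z_i\longrightarrow D(\alpha).$$

In $\mathbb Z^d$, the martingale invariance principle applies once we show that the environment process is ergodic in time. Let $f$ be a bounded invariant function for it. Almost surely, for every particle $j$, the value of $f(\tau_{X^j_t}\eta_t)$ is the same at times $0$ and $1$.

Given the initial configuration, any two particles occupy the same site at time $1$ with positive probability. So, for $\nu_\alpha$-almost every $\eta$, $f(\tau_x\eta)$ takes the same value at all occupied sites $x$. This value is a translation invariant function of $\eta$, and therefore it is constant. Theorem 2 follows. □

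**6. Proof of Theorem 4.** In the last two sections, the process is stationary with law $\nu_\alpha$.

Let $\Psi=\int_0^T\Phi_s(\eta_s)\,ds$, with $\Phi_s$ as in Section 3. Put $\Phi_s=0$ for $s<0$, and let $U$ have source $\partial_x\Phi$. As in (9), and by (4),

$$\mathrm{Var}(\Psi)\le C\int_{-\infty}^T\sum_x\nu_\alpha\big(\eta_x|\nabla U_x(t,\eta-\delta_x)|^2\big)\,dt. \tag{15}$$

If $\partial_x\Phi$ satisfies the hypothesis of Theorem 5(b), it follows that

$$\mathrm{Var}(\Psi)\le CR^d. \tag{16}$$

We will need the following Boltzmann–Gibbs principle, which is proved in Section 7.

LEMMA 4. *Let $A\ge1$. Let $h$ be a smooth function on $[0,A]\times\mathbb R^d$ such that $h$ and its spatial gradient have Gaussian decay in space. If $f\in\mathrm{Lip}$ is local and $\bar f'(\alpha)=0$, then*

$$\mathrm{Var}\Big(N^{-2}\int_0^{AN^2}\sum_xh(t/N^2,x/N)f(\tau_x\eta_t)\,dt\Big)=o(N^d).$$

Let $G_t=e^{t\mathcal D}G$, where $\mathcal D=\sum_i\varphi_i'(\alpha)(z_i\cdot\nabla)^2$. Apply Dynkin's formula to $Y_N(G_{A-t/N^2})$ on $[0,AN^2]$. Up to centering, the drift term is $N^{-d/2}$ times a sum of two kinds of terms.

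The first kind are observables as in Lemma 4, with

$$f=g_i-\varphi_i'(\alpha)\eta_0,\qquad h(t)=(z_i\cdot\nabla)^2G_{A-t}.$$

The second kind is a Taylor error with source $O(N^{-3}e^{-|x|/N})$. By (16), its variance is $O(N^{d-2})$. Therefore, in $L^2$,

$$Y_N(G)(\eta_{AN^2})=Y_N(G_A)(\eta_{t=0})+\mathcal M_N+o(1), \tag{17}$$

where $\mathcal M_N$ is the terminal value of a martingale with jumps $O(N^{-d/2-1})$. By the ergodic theorem, its predictable quadratic variation converges in $L^1$ to

$$\Sigma_A=2\sum_i\varphi_i(\alpha)\int_0^A\|z_i\cdot\nabla G_t\|_{L^2}^2\,dt .$$

So $\mathcal M_N$ converges, in law and in variance, to a centered Gaussian variable with variance $\Sigma_A$. By Plancherel's identity, $\Sigma_\infty$ is the variance in Theorem 4.

It remains to show that the first term on the right-hand side of (17) is small. Put $R=N\sqrt A$ and $y(\eta)=\sum_xG_A(x/N)\eta_x$. With $\beta$ as in (7), consider the field

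$$\partial_xP_{T-t}y-\big[1-\beta((T-t)/R^2)\big]G_A(x/N).$$

It vanishes at time $T$. Since $|\nabla^kG_A(u)|\le CA^{-(d+k)/2}e^{-|u|/\sqrt A}$, its source is $CA^{-d/2}$ times a source as in Theorem 5(b). The subtracted term also satisfies the conclusion of Theorem 5(b), with the same factor. By (4) and (9),

$$\mathrm{Var}\,Y_N(G_A)\le CN^{-d}A^{-d}R^d=CA^{-d/2}.$$

Letting $N\to\infty$ and then $A\to\infty$ proves Theorem 4. □

PROOF OF COROLLARY 1. If $C_\alpha$ were summable, the limiting variance would be a constant multiple of $\|G\|_{L^2}^2$. Then $S_\alpha$ would be constant.

Suppose next that $C_\alpha(x)=o(|x|^{-d})$. Then the limiting covariance vanishes for test functions with disjoint supports. So the inverse Fourier transform of $S_\alpha$ is supported at the origin. Hence $S_\alpha$ is a bounded polynomial, that is, a constant. This proves (i).

For (ii), note that the bounds of Section 4.1 are uniform in $\varepsilon$. So every limit point of $\nu_\alpha$ as $\varepsilon\to0$ is ergodic, has density $\alpha$, and is stationary for independent random walks. By Theorem 1(i) with $v_i=0$, it equals $\pi_\alpha$.

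Hence $\psi_i(\alpha)=\varepsilon W_i(\alpha)+o(\varepsilon)$. Since $W_i'(\alpha)=\pi_\alpha(\dot w_i)$, formula (12) gives $\psi_i'(\alpha)=\varepsilon W_i'(\alpha)+o(\varepsilon)$. Therefore

$$S_\alpha(k)=\alpha+\varepsilon\,\frac{\sum_i(W_i-\alpha W_i')(\alpha)\,(z_i\cdot k)^2}{\sum_ip_i(z_i\cdot k)^2}+o(\varepsilon),$$

which proves (ii). □

**7. Proof of Lemma 4.** Let $T=AN^2$, and extend $h$ by zero to negative times. The solution $U$ in (15) has source

$$N^{-2}\big[h(s/N^2,y/N)\,\tau_y\dot f+O(N^{-1}e^{-|y|/N})\big]\mathbf 1\{s\ge0\}.$$

By Theorem 5(b) with $R=N\sqrt A$, uniformly in $\eta$,

$$N|\nabla U_x(t)|\le C\big(1+\langle T-t,x\rangle/N\big)^{-d-1+\delta/2}.$$

This bound is square integrable in the variables $(t/N^2,x/N)$. By (15) and dominated convergence, it is enough to prove that

$$N^2\nu_\alpha\big(\eta_x|\nabla U_x(t,\eta-\delta_x)|^2\big)\longrightarrow0 \tag{18}$$

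for $t=\bar tN^2$ and $x=\lfloor\bar uN\rfloor$, with $\bar t<A$ and $\bar u$ fixed. Constants below may depend on $\bar t$.

By (12), the constant of Lemma 3 for $\dot f$ is zero. Choose $\chi$ and $r$ with $\dot f+\mathcal A\chi=r$. Also choose $\tilde h\in C_c^\infty((0,A)\times\mathbb R^d)$ with $\|\tilde h\|_\infty\le\|h\|_\infty$. The field $W=N^{-2}\tilde h\,\tau_y\chi$ is $O(N^{-2})$, so it does not affect (18). The difference $U-W$ has source

$$N^{-2}\big[(h-\tilde h)\,\tau_y\dot f+\tilde h\,\tau_yr+O(N^{-1})\big].$$

By Theorem 5(a), for every configuration $\xi$,

$$N^2|\nabla(U-W)_x(t,\xi)|^2\le CJ+C\Theta(\xi)+o(1), \tag{19}$$

where $o(1)$ is uniform in $\xi$, and

$$J=\int_{\bar t}^A\int\frac{(h-\tilde h)^2(s,u)}{(s-\bar t+|u-\bar u|^2)^{(d+1)/2}}\,du\,ds,$$

$$\Theta(\xi)=\frac1N\int_0^{T-t}\sum_y\frac{P_s(\tau_yr^2)(\xi)}{\langle s,y-x\rangle^{d+1}}\,ds .$$

The kernel in $J$ is integrable, so we can make $J$ as small as we wish by the choice of $\tilde h$.

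We must evaluate $\Theta$ at $\xi=\eta-\delta_x$. The law of this configuration is not known to be comparable with $\nu_\alpha$, so we show directly that removing the particle has a negligible effect.

For $\theta\in(0,1)$, let $\Theta_\theta$ be the part of $\Theta$ that comes from the region $\theta N\le\langle s,y-x\rangle\le N/\theta$. The remainder is at most $C\theta\|r\|_\infty^2$.

Since $r^2\in\mathrm{Lip}_b$, the field $\partial_y\Theta_\theta$ is the initial value of a solution whose source is bounded by $C_{\theta,r}N^{-d-2}$. Theorem 5(a) gives

$$|\Theta_\theta(\eta)-\Theta_\theta(\eta-\delta_x)|\le C_{\theta,r}N^{-d}.$$

By Theorem 1(ii) and the contractivity of $P_s$, the variance of $\Theta_\theta$ under $\nu_\alpha$ tends to zero. Its mean is at most $C\nu_\alpha(r^2)$. Since $\eta_x\in L^2(\nu_\alpha)$, we conclude that

$$\limsup_{N\to\infty}\nu_\alpha\big(\eta_x\,\Theta(\eta-\delta_x)\big)\le C\alpha\big(\nu_\alpha(r^2)+\theta\|r\|_\infty^2\big).$$

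Let $\theta\to0$. By (19), the upper limit in (18) is at most $C\alpha\,(J+\nu_\alpha(r^2))$. Both terms can be made arbitrarily small, and the lemma follows. □
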